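\documentclass[11pt]{article}
\usepackage[margin=2.4cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\allowdisplaybreaks
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}{Lemma}[section]
\newtheorem{pro}{Proposition}[section]
\newtheorem{cor}{Corollary}[section]
\theoremstyle{definition}
\newtheorem{rem}{Remark}[section]
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\curl}{curl}
\newcommand{\br}{\overline{\rho}}
\newcommand{\dd}{\,\mathrm{d}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\title{On the Energy Principle for Ideal Incompressible Magnetohydrodynamics:\\ Nonlinear Instability of Static Equilibria}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The energy principle of Bernstein, Frieman, Kruskal and Kulsrud predicts that a plasma at rest is unstable whenever the second variation $\delta W$ of its potential energy takes a negative value. We prove this prediction for the nonlinear equations of ideal, inhomogeneous, incompressible magnetohydrodynamics in a smooth bounded domain with a perfectly conducting wall. The equilibrium may be any smooth one whose field lines separate at most polynomially. In particular, every configuration of nested pressure surfaces around nondegenerate magnetic axes is admitted. No symmetry, growing eigenmode or spectral gap is assumed. More precisely, we construct a nontrivial classical solution that converges exponentially to the equilibrium as $t\to-\infty$. Hence perturbations that are arbitrarily small in any Sobolev norm produce a velocity of fixed size in $L^2$ within a logarithmic time. The criterion is sharp in the following sense: such a solution exists if and only if $\delta W$ takes a negative value, and the supremum of the attainable rates is the variational growth rate. The main step is a polynomial resolvent bound for the force operator in all Sobolev spaces, which shows that its unstable spectral subspaces contain smooth displacements.
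\end{abstract}

\section{Introduction}

A plasma held at rest by a magnetic field is exposed to several fast instabilities. A column carrying a current may neck or kink, a pressure gradient may interchange flux tubes, and a dense layer resting on a lighter one may overturn through the Rayleigh--Taylor (RT) instability. The tension of the field lines opposes all these motions. The outcome of the competition is routinely predicted by the energy principle \cite{BFKK}, which is a basic tool in the design of confinement devices \cite{Freidberg}.

The energy principle is a statement about linearized equations. In this work we show that its prediction of instability is valid for the nonlinear equations of ideal incompressible magnetohydrodynamics (MHD):
\begin{equation}\label{MHD}
\begin{cases}
\partial_t\rho+u\cdot\nabla\rho=0&\text{in }\Omega,\\
\rho(\partial_tu+u\cdot\nabla u)+\nabla\pi=h\cdot\nabla h-\rho\nabla G&\text{in }\Omega,\\
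\partial_th+u\cdot\nabla h=h\cdot\nabla u,\qquad \dv u=\dv h=0&\text{in }\Omega,\\
u\cdot n=h\cdot n=0&\text{on }\Gamma.
\end{cases}
\end{equation}
Here $\Omega\subset\mathbb R^3$ is a bounded domain with boundary $\Gamma$ and outward unit normal $n$. The unknowns are the density $\rho>0$, the velocity $u$, the magnetic field $h$ and the total pressure $\pi$. The gravitational potential $G=G(x)$ is given. The homogeneous model of \cite{AK,FV} is the case $\rho\equiv1$, $G\equiv0$.

\subsection{Problem setting}

A static equilibrium is a solution $(\rho,u,h,\pi)=(\br,0,B,\Pi)$ that does not depend on time, so that
\begin{equation}\label{equil}
B\cdot\nabla B=\nabla\Pi+\br\nabla G,\quad \dv B=0\ \text{ in }\Omega,\qquad B\cdot n=0\ \text{ on }\Gamma.
\end{equation}
We associate with it two differential operators and a symmetric matrix:
\[
T\xi:=B\cdot\nabla\xi,\qquad L\xi:=B\cdot\nabla\xi-\xi\cdot\nabla B,\qquad A:=\nabla^2\Pi+\br\,\nabla^2G .
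\]
Put $\varrho=\rho-\br$, $b=h-B$ and $q=\pi-\Pi$. The perturbation $U=(\varrho,u,b)$ solves
\begin{equation}\label{pert}
\begin{cases}
\partial_t\varrho+u\cdot\nabla\br=N_1:=-u\cdot\nabla\varrho,\\
\br\,\partial_tu+\nabla q-Tb-b\cdot\nabla B+\varrho\nabla G=N_2:=b\cdot\nabla b-\varrho\,\partial_tu-(\br+\varrho)u\cdot\nabla u,\\
\partial_tb-Lu=N_3:=b\cdot\nabla u-u\cdot\nabla b,
\end{cases}
\end{equation}
where $u$ and $b$ are solenoidal and tangent to $\Gamma$. We call \eqref{pert} the \emph{perturbed MHD problem}.

\subsection{The energy principle}

A direct computation gives $TL\xi+L\xi\cdot\nabla B=T^2\xi-\xi\cdot\nabla(B\cdot\nabla B)$. By \eqref{equil}, therefore,
\begin{equation}\label{force}
TL\xi+L\xi\cdot\nabla B+(\xi\cdot\nabla\br)\nabla G=T^2\xi-A\xi .
\end{equation}
Let $\xi$ be a displacement, that is, a solenoidal field tangent to $\Gamma$. By \eqref{force}, the triple $(-\xi\cdot\nabla\br,\partial_t\xi,L\xi)$ solves the linearization of \eqref{pert} provided that
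\begin{equation}\label{lin}
\br\,\partial_t^2\xi-T^2\xi+A\xi+\nabla q=0 .
\end{equation}
The potential energy of \eqref{lin} is the \emph{competitive energy}
\begin{equation}\label{E}
E(\xi):=\int_\Omega\big(|T\xi|^2+A\xi\cdot\xi\big)\dd x ,
\end{equation}
in which the bending of the field lines competes with pressure and gravity. With $Q=\curl(\xi\times B)=L\xi$ and $J=\curl B$, it follows from \eqref{force} and an integration by parts that
\[
E(\xi)=\int_\Omega\big(|Q|^2+J\cdot(\xi\times Q)-(\xi\cdot\nabla\br)(\xi\cdot\nabla G)\big)\dd x .
\]
This is the functional $2\delta W$ of \cite{BFKK} on incompressible displacements. Laval, Mercier and Pellat \cite{LMP} showed that a negative value of $\delta W$ forces exponential growth for the linearized equations. Their argument does not produce an eigenmode. Indeed, the force operator has no compact resolvent, and its unstable spectrum may be essential \cite{DG,Hameiri}. We refer to \cite{FV} for further linear criteria and to \cite{BGT} for the linear instability of the $z$-pinch.

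\subsection{Nonlinear instability}

For the ideal equations, nonlinear instability has been established for stratified equilibria of a periodic slab, by Hwang and Guo \cite{HG} without a magnetic field and by Hwang \cite{Hwang} with one. There the Fourier transform reduces \eqref{lin} to an ordinary differential equation and yields smooth growing modes. In viscous models such modes come from ellipticity; see, e.g., \cite{JJ,JJZ}.

The general methods have similar requirements. Grenier's method \cite{Grenier} starts from a smooth growing mode or a Fourier packet of such modes. The theorem of Friedlander, Strauss and Vishik \cite{FSV} uses a spectral gap and detects instability in a high Sobolev norm. Unstable manifolds for ideal fluids were constructed by Lin and Zeng \cite{LZ} and, recently, by Shatah and Zeng \cite{SZ} and by Shao and Yang \cite{SY}. These constructions rest on a splitting of the linear dynamics in high Sobolev spaces, which is either assumed or read off from the special form of the equilibrium. A displacement with $E(\xi)<0$ supplies none of this information. To our knowledge, it has remained open whether such a displacement implies nonlinear instability in the energy norm for curved fields in a general container, for instance in a tokamak.

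We answer this question affirmatively for all equilibria whose field lines separate at most polynomially; see Theorem \ref{thm1} and Corollary \ref{cor1}. Theorem \ref{thm2} shows that the criterion and the growth rate are sharp.

Our formulation of the threshold follows the work of Jiang, Lv and Wu \cite{JLW} on phase separation in the Abels--Garcke--Gr\"un model, which builds on the bootstrap method of Guo and Strauss \cite{GS}. In \cite{JLW}, the sign of a competitive energy gives the threshold and its supremum gives the largest growth rate. The maximality of this rate, together with a Gronwall-type inequality, then controls the nonlinear error until an escape time. Dissipation is used there to attain the supremum and to gain regularity. Since \eqref{MHD} has no dissipation, we obtain regularity from a second use of the competitive energy, namely from its symmetry in suitably averaged higher-order norms.

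\medskip
\noindent\textit{Outline of this paper.} Section \ref{sec2} contains the assumptions, the main results and a description of their proofs. Section \ref{sec3} treats the regularity of the linearized problem. Theorems \ref{thm1} and \ref{thm2} are proved in Section \ref{sec4}. In Appendix \ref{app} we verify the assumptions for several classes of equilibria.

\section{Main Results}\label{sec2}

\subsection{Preliminaries}

We write $\|\cdot\|_k$ for the norm of $H^k=H^k(\Omega)$ and $\langle\cdot,\cdot\rangle$ for the inner product of $L^2$. In linear problems, functions may be complex valued. The solenoidal fields in $H^k$ that are tangent to $\Gamma$ form the space $H^k_\sigma$, and we set $L^2_\sigma=H^0_\sigma$ and $C^\infty_\sigma=\bigcap_kH^k_\sigma$. The Leray projection $P$ onto $L^2_\sigma$ is bounded on every $H^k$, and $(I-P)f$ is a gradient. In particular, $C^\infty_\sigma$ is dense in $H^k_\sigma$. Vector fields, regarded as differential operators, act on Cartesian components. The symbol $\lesssim$ denotes an inequality up to a constant independent of the functions being estimated.

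Let $\Phi_\tau$ be the flow of $B$. It consists of volume-preserving diffeomorphisms of $\overline\Omega$. Our assumptions are the following.
\begin{itemize}
\item[$(\mathbf{A0})$] $\Omega$ is bounded and connected, $\Gamma$ is of class $C^\infty$, and $G\in C^\infty(\overline\Omega)$.
\item[$(\mathbf{A1})$] $\br,B,\Pi\in C^\infty(\overline\Omega)$ satisfy \eqref{equil}, and $\min\br>0$.
\item[$(\mathbf{A2})$] There are constants $C,m$ such that $\sup_{\overline\Omega}|\nabla\Phi_\tau|\le C(1+|\tau|)^m$ for all $\tau\in\mathbb R$.
\end{itemize}
Under $(\mathbf{A2})$, every $C^j$ norm of $\Phi_\tau$ grows at most polynomially. Indeed, for $|\alpha|\ge2$ the function $\partial^\alpha\Phi_\tau$ solves the variational equation with zero initial value and a source that is polynomial in derivatives of lower order. The propagator of this equation from time $s$ to time $\tau$ is $(\nabla\Phi_{\tau-s})\circ\Phi_s$, so the claim follows by induction.

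The \emph{largest growth rate} $\Lambda\in[0,\infty)$ is defined by
\begin{equation}\label{Lam}
\Lambda^2:=\max\Big\{0,\ \sup_{0\ne\xi\in C^\infty_\sigma}\frac{-E(\xi)}{\|\sqrt{\br}\,\xi\|_0^2}\Big\}.
\end{equation}

We use the following classical result of Secchi \cite{Secchi}; for constant density see also Schmidt \cite{Schmidt}.

\begin{pro}\label{lwp}
Suppose that $(\mathbf{A0})$ holds and $k\ge3$. For initial data $(\rho_0,u_0,h_0)\in H^k\times H^k_\sigma\times H^k_\sigma$ with $\min\rho_0>0$, the system \eqref{MHD} has a unique solution in $C([0,t_*];H^k\times H^k_\sigma\times H^k_\sigma)$. The time $t_*>0$ depends on the data only through a bound for their norm and a lower bound for $\rho_0$.
\end{pro}

\subsection{Instability and its threshold}

\begin{thm}\label{thm1}
Suppose that $(\mathbf{A0})$--$(\mathbf{A2})$ hold and that
\begin{equation}\label{neg}
E(\xi)<0\quad\text{for some }\xi\in C^\infty_\sigma .
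\end{equation}
Let $k\ge3$ and $0<\lambda<\Lambda$. Then the perturbed MHD problem has a solution $U\in C((-\infty,0];H^k\times H^k_\sigma\times H^k_\sigma)$ with $\br+\varrho>0$ such that, for some constants $c_1,c_2>0$,
\begin{equation}\label{rates}
c_1e^{\Lambda t}\le\|u(t)\|_0,\qquad \|U(t)\|_k\le c_2e^{\lambda t}\qquad\text{for all }t\le0 .
\end{equation}
Consequently, the equilibrium is nonlinearly unstable: for every $\delta\in(0,c_2)$ there is a solution $U^\delta\in C([0,t^\delta];H^k)$ of \eqref{pert} with
\[
\|U^\delta(0)\|_k\le\delta,\qquad \|u^\delta(t^\delta)\|_0\ge c_1,\qquad t^\delta:=\lambda^{-1}\ln(c_2/\delta).
\]
\end{thm}

The converse needs no assumption on the field lines.

\begin{thm}\label{thm2}
Suppose that $(\mathbf{A0})$ and $(\mathbf{A1})$ hold. Let $U\in C((-\infty,0];H^3\times H^3_\sigma\times H^3_\sigma)$ be a solution of \eqref{pert} with $\br+\varrho>0$ and $\|U(t)\|_3\lesssim e^{\lambda t}$ for some $\lambda>\Lambda$. Then $U\equiv0$.
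\end{thm}

Thus, under $(\mathbf{A0})$--$(\mathbf{A2})$, a nontrivial solution issues from the equilibrium at an exponential rate if and only if \eqref{neg} holds, and $\Lambda$ is the supremum of these rates.

When $G=0$, the equilibrium condition reads $J\times B=\nabla p$ with $p=\Pi-|B|^2/2$. We say that the equilibrium has \emph{nested pressure surfaces} if the critical set of $p$ in $\overline\Omega$ consists of finitely many disjoint smooth closed curves in $\Omega$, the magnetic axes, along which $\nabla^2p$ is definite on the normal planes. This is the usual geometry of toroidal confinement. Proposition \ref{nested} shows that it implies $(\mathbf{A2})$, which gives the following result.

\begin{cor}\label{cor1}
Suppose that $(\mathbf{A0})$ and $(\mathbf{A1})$ hold, $G=0$, and the equilibrium has nested pressure surfaces. If \eqref{neg} holds, then all conclusions of Theorem \ref{thm1} are valid.
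\end{cor}

\begin{rem}
It matters that the escape takes place in $L^2$. In a sheared field, phase mixing of Alfv\'en waves can make high Sobolev norms grow whatever the sign of $E$. In Theorem \ref{thm1} the kinetic energy reaches a size independent of $\delta$ while the solution is still classical.
\end{rem}

\begin{rem}
For $B=0$, Theorem \ref{thm1} gives the nonlinear RT instability of an ideal fluid in an arbitrary smooth container and an arbitrary smooth potential. Further examples are given in Appendix \ref{app}.
\end{rem}

\begin{rem}
Assumption $(\mathbf{A2})$ excludes hyperbolic closed field lines, and Theorem \ref{thm1} says nothing about such equilibria. We do not treat compressible plasmas or a plasma--vacuum interface. Moreover, Theorem \ref{thm2} rules out exponential departure when $E\ge0$, but it does not assert Lyapunov stability.
\end{rem}

\subsection{Strategy of proofs}

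The competitive energy defines a self-adjoint operator $F$ on $L^2_\sigma$ whose spectrum has the maximum $\Lambda^2$. The spectral theorem gives solutions of \eqref{lin} that decay as $t\to-\infty$. However, they belong a priori only to the energy space, and the nonlinear terms lose a derivative. We therefore show that $(z-F)^{-1}$ is bounded on $H^k_\sigma$ by a power of $|\Im z|^{-1}$.

Ordinary derivatives do not commute with $T$, and the commutators are of top order. We transport the derivatives by $\Phi_\tau$ and average in $\tau$ with the weight $e^{-\varepsilon|\tau|}$. In the resulting inner product, $T$ is skew-symmetric up to an error of size $\varepsilon$, and $(\mathbf{A2})$ makes all other constants polynomial in $\varepsilon^{-1}$. The choice $\varepsilon\sim|\Im z|$ then gives the bound. The averaging is inspired by adapted metrics in dynamics \cite{Mather}, and the choice of $\varepsilon$ by the Combes--Thomas argument \cite{CT}. The pressure at the wall is handled by estimating tangential derivatives first.

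The proof of Theorem \ref{thm1} then has four steps.
\begin{itemize}
\item We derive a Gronwall-type energy inequality for the error (Lemma \ref{gronwall}).
\item We obtain a smooth unstable solution of \eqref{lin} from the Helffer--Sj\"ostrand formula (Proposition \ref{packet}). It replaces the maximizer used in \cite{JLW}.
\item We correct this solution to arbitrary order, as in \cite{Grenier} (Proposition \ref{approx}). No resonance occurs, because twice its rate exceeds the largest growth rate.
\item We estimate the error and let the initial time tend to $-\infty$.
\end{itemize}

\section{Regularity of the Linearized Problem}\label{sec3}

Throughout this section we assume $(\mathbf{A0})$--$(\mathbf{A2})$ and study the equation
\begin{equation}\label{res}
z\br\,\xi-T^2\xi+A\xi+\nabla q=f,\qquad \xi\in L^2_\sigma,\quad z\in\mathbb C .
\end{equation}
Note that $T$ is skew-symmetric in $L^2$. Also, the commutator of two fields in $C^\infty_\sigma$ lies in $C^\infty_\sigma$, so $L$ maps this space to itself.

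\subsection{A priori estimates}

Fix real smooth vector fields $Z_1,\dots,Z_M$ that are tangent to $\Gamma$ and generate all such fields over $C^\infty(\overline\Omega)$. For instance, one may take $d\,e_i$ and $\nabla d\times e_i$, where $d$ is a defining function of $\Omega$. For $k\ge1$ put
\[
|\xi|_k^2:=\|\xi\|_{k-1}^2+\sum_{i_1,\dots,i_k}\|Z_{i_1}\cdots Z_{i_k}\xi\|_0^2 .
\]
The first lemma says that derivatives of a displacement are almost orthogonal to gradients.

\begin{lem}\label{orth}
Let $k\ge1$ and $D=X_1\cdots X_k$, where the $X_i$ are real smooth vector fields. For $\xi\in C^\infty_\sigma$ and $\varphi\in C^\infty(\overline\Omega)$,
\[
|\langle D\xi,\nabla\varphi\rangle|\lesssim\mathcal N(\xi)\,\|\nabla\varphi\|_0\prod_{i=1}^k\|X_i\|_{C^{k+1}} .
\]
Here $\mathcal N(\xi)=\|\xi\|_{k-1}$ if all the $X_i$ are tangent to $\Gamma$, and $\mathcal N(\xi)=\|\xi\|_k^{1-\frac1{2k}}|\xi|_k^{\frac1{2k}}$ in general.
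\end{lem}

\begin{proof}
By homogeneity we may assume $\|X_i\|_{C^{k+1}}\le1$. Write $X=X_1$, $D'=X_2\cdots X_k$ and $\eta=D'\xi$. Two integrations by parts give
\[
\langle X\cdot\nabla\eta,\nabla\varphi\rangle=\big\langle(\dv\eta)X+\eta\cdot\nabla X-(\dv X)\eta,\nabla\varphi\big\rangle+\int_\Gamma Y\cdot\nabla\overline\varphi\dd S,
\]
where $Y:=(X\cdot n)\eta-(\eta\cdot n)X$. Since $\dv\xi=0$, the function $\dv\eta=[\dv,D']\xi$ contains at most $k-1$ derivatives of $\xi$. So the first term is $\lesssim\|\xi\|_{k-1}\|\nabla\varphi\|_0$. Since $Y\cdot n=0$, only the tangential gradient of $\varphi$ enters the boundary term. This term is therefore $\lesssim\|Y\|_{H^{1/2}(\Gamma)}\|\nabla\varphi\|_0$.

Suppose that all the $X_i$ are tangent, and extend $n$ smoothly. On $\Gamma$ we have $X\cdot n=0$ and $D'(\xi\cdot n)=0$. Hence $\eta\cdot n$ vanishes on $\Gamma$ if $k=1$, and it contains at most $k-2$ derivatives of $\xi$ if $k\ge2$. The trace theorem gives $\|Y\|_{H^{1/2}(\Gamma)}\lesssim\|\xi\|_{k-1}$.

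In the general case it suffices to show that
\begin{equation}\label{trace}
\|\partial^\alpha g\|^2_{H^{1/2}(\Gamma)}\lesssim\|g\|_k^{2-\frac1k}|g|_k^{\frac1k}\qquad\text{for }|\alpha|\le k-1 .
\end{equation}
We localize, flatten $\Gamma$ to $\{x_3=0\}$, and extend $g$ by a higher-order reflection in $x_3$. The extension is bounded in $H^k$ and commutes with $\partial_1,\partial_2$. Let $\zeta=(\zeta',\zeta_3)$ be the Fourier variable and $\langle\zeta\rangle=(1+|\zeta|^2)^{1/2}$. The one-dimensional inequality $|w(0)|^2\le2\|w\|_{L^2}\|w'\|_{L^2}$ and H\"older's inequality yield
\[
\|\partial^\alpha g(\cdot,0)\|^2_{H^{1/2}}\lesssim\|g\|_k\,\big\|\langle\zeta'\rangle\langle\zeta\rangle^{k-1}\widehat g\big\|_{L^2}\lesssim\|g\|_k^{2-\frac1k}\big\|\langle\zeta'\rangle^k\widehat g\big\|_{L^2}^{\frac1k}.
\]
The last norm involves only tangential derivatives, so \eqref{trace} follows.
\end{proof}

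Next we show that the pressure and the derivatives along $B$ cause no loss of regularity.

\begin{lem}\label{along}
Let $j\ge0$ and $\kappa>0$. Every smooth solution of \eqref{res} with $|z|\le\kappa$ satisfies
\[
\|T\xi\|_j+\|T^2\xi\|_j+\|\nabla q\|_j\lesssim\|\xi\|_j+\|f\|_j .
\]
\end{lem}

\begin{proof}
We have $T^2\xi-L^2\xi=L\xi\cdot\nabla B+T(\xi\cdot\nabla B)$, and hence
\begin{equation}\label{TL}
\|T^2\xi-L^2\xi\|_j\lesssim\|\xi\|_j+\|T\xi\|_j .
\end{equation}
As $L^2\xi\in C^\infty_\sigma$, applying $I-P$ to \eqref{res} gives $\nabla q=(I-P)(f-z\br\xi-A\xi+T^2\xi-L^2\xi)$. Using \eqref{res} once more, we get
\[
\|\nabla q\|_j+\|T^2\xi\|_j\lesssim\|f\|_j+\|\xi\|_j+\|T\xi\|_j .
\]
Taylor's formula $\xi\circ\Phi_s=\xi+sT\xi+\int_0^s(s-\tau)(T^2\xi)\circ\Phi_\tau\dd\tau$ shows that $\|T\xi\|_j\lesssim s\|T^2\xi\|_j+s^{-1}\|\xi\|_j$ for $0<s\le1$. The lemma follows on taking $s$ small.
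\end{proof}

The following estimate is the main step of the paper.

\begin{pro}\label{apriori}
For every $k\ge0$ and $\kappa>0$ there are constants $C,\ell$ such that every smooth solution of \eqref{res} with $|z|\le\kappa$ and $\Im z\neq0$ satisfies
\begin{equation}\label{poly}
\|\xi\|_k\le C|\Im z|^{-\ell}\|f\|_k .
\end{equation}
The same constants serve if $\br$ is replaced in the term $z\br\xi$ by $\rho_s=1-s+s\br$, $s\in[0,1]$.
\end{pro}

\begin{proof}
We use only the smoothness and positivity of $\br$ and the symmetry of $A$, so the last assertion will be clear. Let $\beta=|\Im z|$ and $\rho_*=\min\br$. We write $a\preccurlyeq a'$ if $a\le C\beta^{-\ell}a'$ with $C,\ell$ independent of $z,\xi,f$. Testing \eqref{res} by $\xi$ and taking imaginary parts gives $\beta\rho_*\|\xi\|_0\le\|f\|_0$. Now let $k\ge1$, and assume inductively that
\begin{equation}\label{ind}
\|\xi\|_{k-1}\preccurlyeq\|f\|_{k-1}.
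\end{equation}
Put $S:=\|\xi\|_k+\|f\|_k$.

\emph{Step 1: transported derivatives.} Let $D$ be either a product $Z_{i_1}\cdots Z_{i_k}$ or a derivative $\partial^\alpha$ with $|\alpha|=k$. Let $\mathcal N$ be the corresponding quantity in Lemma \ref{orth}. Define
\[
D_\tau g:=\big(D(g\circ\Phi_{-\tau})\big)\circ\Phi_\tau .
\]
Then $D_\tau$ is a product of $k$ vector fields whose $C^j$ norms grow at most polynomially in $\tau$. They are tangent to $\Gamma$ in the first case. Moreover, $\partial_\tau D_\tau=TD_\tau-D_\tau T$.

Set $y=D_\tau\xi$, $y_1=D_\tau T\xi$ and $y_2=D_\tau T^2\xi$. Then $\partial_\tau y=Ty-y_1$ and $\partial_\tau y_1=Ty_1-y_2$. Since $T$ is skew-symmetric,
\[
\frac{\mathrm d}{\mathrm d\tau}\langle y_1,y\rangle=-\langle y_2,y\rangle-\|y_1\|_0^2 .
\]
Applying $D_\tau$ to \eqref{res} and testing by $y$, we thus obtain
\begin{equation}\label{ident}
z\|\sqrt{\br}\,y\|_0^2+\|y_1\|_0^2+\langle Ay,y\rangle+\frac{\mathrm d}{\mathrm d\tau}\langle y_1,y\rangle=I(\tau),
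\end{equation}
where
\[
I(\tau):=\big\langle D_\tau f-[D_\tau,z\br+A]\xi-[D_\tau,\nabla]q,\ y\big\rangle-\langle\nabla D_\tau q,y\rangle .
\]
The first commutator contains at most $k-1$ derivatives of $\xi$. The second contains at most $k-1$ derivatives of $\nabla q$, and it does not contain $q$ itself. We estimate it by Lemma \ref{along} with $j=k-1$. For the last term we use Lemma \ref{orth} with $\varphi=D_\tau q$, and Lemma \ref{along} with $j=k$. Since $\|\xi\|_{k-1}\lesssim\mathcal N(\xi)$ in both cases, there is an exponent $m'$ such that
\begin{equation}\label{Ibound}
|I(\tau)|\lesssim(1+|\tau|)^{m'}S\,\big(\|f\|_k+\mathcal N(\xi)\big).
\end{equation}

\emph{Step 2: averaging.} Let $0<\varepsilon\le1$ and $w(\tau)=e^{-\varepsilon|\tau|}$. Define the finite quantities
\[
Y^2=\int_{\mathbb R}w\|y\|_0^2\dd\tau,\qquad Y_1^2=\int_{\mathbb R}w\|y_1\|_0^2\dd\tau,\qquad\mathcal I=\int_{\mathbb R}w|I|\dd\tau .
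\]
We multiply \eqref{ident} by $w$ and integrate. As $|w'|=\varepsilon w$, the term with the $\tau$-derivative contributes at most $\varepsilon YY_1\le\varepsilon(Y^2+Y_1^2)/2$ in modulus. With $C_1=\kappa\max\br+\max|A|$, the real part gives
\[
Y_1^2\le(2C_1+1)Y^2+2\mathcal I .
\]
The terms $\|y_1\|_0^2$ and $\langle Ay,y\rangle$, which form the competitive energy, are real. Hence the imaginary part gives
\[
\beta\rho_*Y^2\le\frac\varepsilon2(Y^2+Y_1^2)+\mathcal I\le\varepsilon(C_1+1)Y^2+2\mathcal I .
\]
Choose $\varepsilon=\min\{1,\beta\rho_*/(2C_1+2)\}$. Then $Y^2\le4\mathcal I/(\beta\rho_*)$, and \eqref{Ibound} yields
\begin{equation}\label{Y}
Y^2\preccurlyeq S\,\big(\|f\|_k+\mathcal N(\xi)\big).
\end{equation}

\emph{Step 3: conclusion.} Since $\Phi_\tau$ preserves volume, $\|y(\tau)\|_0=\|D(\xi\circ\Phi_{-\tau})\|_0$. Composition with $\Phi_\tau$ is bounded in each of the norms $\|\cdot\|_{k-1}$, $|\cdot|_k$ and $\|\cdot\|_k$, uniformly for $|\tau|\le1$. On this interval $w\ge e^{-1}$. Summing \eqref{Y} over the tangential products $D$ and using \eqref{ind}, we therefore find
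\[
|\xi|_k^2\preccurlyeq S\|f\|_k .
\]
Summing \eqref{Y} over the derivatives $\partial^\alpha$ and inserting this bound, we obtain
\[
S^2\preccurlyeq S\Big(\|f\|_k+S^{1-\frac1{2k}}|\xi|_k^{\frac1{2k}}\Big)\preccurlyeq S^{2-\frac1{4k}}\|f\|_k^{\frac1{4k}} .
\]
Hence $S\preccurlyeq\|f\|_k$, which completes the induction.
\end{proof}

\subsection{Solvability in smooth functions}

Let $\mathcal V\subset L^2_\sigma$ be the completion of $C^\infty_\sigma$ in the norm $\|\xi\|_0+\|T\xi\|_0$. The form $E(\xi,\eta)=\langle T\xi,T\eta\rangle+\langle A\xi,\eta\rangle$ is closed and bounded below on $\mathcal V$. We equip $L^2_\sigma$ with the inner product $\langle\br\,\cdot,\cdot\rangle$ and define a self-adjoint operator $F$ by
\[
\langle\br F\xi,\eta\rangle=-E(\xi,\eta)\qquad\text{for all }\eta\in\mathcal V .
\]
It commutes with complex conjugation. By \eqref{Lam}, its spectrum lies in $(-\infty,\Lambda^2]$ and contains $\Lambda^2$ if \eqref{neg} holds.

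For $z\notin(-\infty,\Lambda^2]$ and $f\in L^2$, let $\mathcal R(z)f\in\mathcal V$ be the unique solution $\xi$ of
\begin{equation}\label{weak}
z\langle\br\xi,\eta\rangle+E(\xi,\eta)=\langle f,\eta\rangle\qquad\text{for all }\eta\in\mathcal V .
\end{equation}
The operator $\mathcal R(z)$ is holomorphic in $z$ on $L^2$, and $(z-F)^{-1}\xi_0=\mathcal R(z)(\br\xi_0)$ for $\xi_0\in L^2_\sigma$. For smooth $\xi\in C^\infty_\sigma$ and smooth $f$, the equations \eqref{weak} and \eqref{res} are equivalent.

\begin{pro}\label{smooth}
For every $k\ge0$, the map $z\mapsto\mathcal R(z)$ is holomorphic on $\mathbb C\setminus(-\infty,\Lambda^2]$ with values in the bounded operators from $H^k$ to $H^k_\sigma$. For $|z|\le\kappa$ and $\Im z\ne0$, its norm is at most $C|\Im z|^{-\ell}$.
\end{pro}

\begin{proof}
The pull-backs $\xi\mapsto(\nabla\Phi_\tau)^{-1}\xi\circ\Phi_\tau$ form a strongly continuous group on $H^k_\sigma$ with generator $L$. Let $\mathcal X_k$ be the domain of the square of this generator, with the graph norm. The group leaves $C^\infty_\sigma$ invariant. Approximating in $H^k_\sigma$ and mollifying in $\tau$, we see that $C^\infty_\sigma$ is dense in $\mathcal X_k$.

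By \eqref{TL}, the operators
\[
\mathcal M_{z,s}\xi:=P(z\rho_s\xi-T^2\xi+A\xi),\qquad \Im z>0,\quad s\in[0,1],
\]
extend to a norm-continuous family of bounded operators from $\mathcal X_k$ to $H^k_\sigma$. Proposition \ref{apriori}, Lemma \ref{along} and density give $\|\xi\|_{\mathcal X_k}\lesssim\|\mathcal M_{z,s}\xi\|_k$, locally uniformly in $(z,s)$.

Take $s=0$ and $z=\mu^2$, where $\arg\mu=\pi/4$ and $|\mu|$ is large. Then $(\mu\pm L)^{-1}=O(|\mu|^{-1})$ on $H^k_\sigma$. Hence $z-L^2=(\mu-L)(\mu+L)$ is invertible, and $L^j(z-L^2)^{-1}=O(|\mu|^{j-2})$ for $j=0,1$. In view of \eqref{TL}, a Neumann series shows that $\mathcal M_{z,0}$ is invertible. By the method of continuity, every $\mathcal M_{z,s}$ is invertible.

For smooth $f$, the field $\mathcal M_{z,1}^{-1}Pf$ belongs to every $\mathcal X_k$. It is thus a smooth solution of \eqref{res}, and it equals $\mathcal R(z)f$. This proves the proposition for $\Im z>0$, and for $\Im z<0$ by conjugation.

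Finally, let $z_0>\Lambda^2$ be real and $0<a<z_0-\Lambda^2$. For $f\in H^k$, the function
\[
g(z):=\big((z-z_0)^2-a^2\big)^\ell\,\mathcal R(z)f
\]
is holomorphic with values in $L^2$ near the disc $|z-z_0|\le a$; here we take $\ell$ to be an integer. On the boundary circle we have $|(z-z_0)^2-a^2|=2a|\Im z|$. So $\|g(z)\|_k\lesssim\|f\|_k$ at all of its nonreal points. Cauchy's formula for $g$ therefore converges in $H^k$, which proves the assertion near $z_0$.
\end{proof}

\section{Nonlinear Instability}\label{sec4}

\subsection{Proof of Theorem \ref{thm1}}

We begin with the Gronwall-type energy inequality. It does not require $(\mathbf{A2})$. Let $\widehat U=(\widehat\varrho,\widehat u,\widehat b)$ be smooth and real, with $\widehat u(t),\widehat b(t)\in C^\infty_\sigma$. We say that $\widehat U$ has the \emph{residual} $R=(R_1,R_2,R_3)$ if, with some pressure $\widehat q$, it solves \eqref{pert} with $N_i+R_i$ in place of $N_i$.

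\begin{lem}\label{gronwall}
For $k\ge3$ there are constants $\delta_1,K>0$, depending only on $k$, $\Omega$, $G$ and the equilibrium, with the following property. Let $U$ be a solution of \eqref{pert}, continuous in $H^k$. Let $\widehat U$ have the residual $R$, and put $V=U-\widehat U$. On any time interval where
\begin{equation}\label{small}
\|\widehat U\|_{k+1}+\|\partial_t\widehat u\|_k\le\delta_1,\qquad\|V\|_k\le\delta_1,
\end{equation}
we have $\br+\varrho\ge\frac12\min\br$ and $\|\partial_tV\|_{k-1}\le K(\|V\|_k+\|R\|_k)$. Moreover, there is a functional $\mathcal E$ with $K^{-1}\|V\|_k^2\le\mathcal E\le K\|V\|_k^2$ such that
\begin{equation}\label{gr}
\frac{\mathrm d}{\mathrm dt}\mathcal E\le K\big(\mathcal E+\|R\|_k^2\big).
\end{equation}
\end{lem}

\begin{proof}
Write $V=(r,v,c)$, $\rho=\br+\varrho$, $h=B+b$ and $\widetilde q=q-\widehat q$. The lower bound for $\rho$ follows from Sobolev's inequality if $\delta_1$ is small. The error satisfies
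\begin{equation}\label{err}
\begin{cases}
\partial_tr+u\cdot\nabla r=f_1,\\
\partial_tv+u\cdot\nabla v-\rho^{-1}h\cdot\nabla c+\rho^{-1}\nabla\widetilde q=f_2,\\
\partial_tc+u\cdot\nabla c-h\cdot\nabla v=f_3,
\end{cases}
\end{equation}
where
\begin{align*}
f_1&=-v\cdot\nabla(\br+\widehat\varrho)-R_1,\qquad\qquad f_3=c\cdot\nabla\widehat u-v\cdot\nabla(B+\widehat b)-R_3,\\
f_2&=-v\cdot\nabla\widehat u+\rho^{-1}\big(c\cdot\nabla(B+\widehat b)-r(\partial_t\widehat u+\widehat u\cdot\nabla\widehat u+\nabla G)-R_2\big).
\end{align*}
Put $\mathcal B=\|V\|_k+\|R\|_k$. Since $H^k$ is an algebra, \eqref{small} gives $\|f_i\|_k\lesssim\mathcal B$.

The fields $u,h,v,c$ are solenoidal and tangent to $\Gamma$. The divergence and the normal trace of the second equation in \eqref{err} therefore read
\begin{align*}
\dv(\rho^{-1}\nabla\widetilde q)&=\dv f_2-\partial_iu_j\partial_jv_i+\rho^{-1}\partial_ih_j\partial_jc_i+\nabla\rho^{-1}\cdot(h\cdot\nabla c)&&\text{in }\Omega,\\
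\rho^{-1}\partial_n\widetilde q&=f_2\cdot n+v\cdot(u\cdot\nabla n)-\rho^{-1}c\cdot(h\cdot\nabla n)&&\text{on }\Gamma,
\end{align*}
with summation over $i,j$. The right-hand sides are $\lesssim\mathcal B$ in $H^{k-1}(\Omega)$ and $H^{k-1/2}(\Gamma)$, respectively. As $\rho$ is bounded in $H^k$ and bounded below, the elliptic estimate for the Neumann problem yields $\|\nabla\widetilde q\|_k\lesssim\mathcal B$. The bound for $\partial_tV$ now follows from \eqref{err}.

Define
\[
\mathcal E:=\sum_{|\alpha|\le k}\int_\Omega\big(|\partial^\alpha r|^2+\rho|\partial^\alpha v|^2+|\partial^\alpha c|^2\big)\dd x .
\]
We apply $\partial^\alpha$ to \eqref{err} and test by $(\partial^\alpha r,\rho\,\partial^\alpha v,\partial^\alpha c)$. The transport terms drop out because $\partial_t\rho+u\cdot\nabla\rho=0$. The two magnetic terms cancel because $h\cdot\nabla$ is skew-symmetric. The commutators of $\partial^\alpha$ with $u\cdot\nabla$, $h\cdot\nabla$ and $\rho^{-1}h\cdot\nabla$ produce terms that are $\lesssim\|V\|_k$ in $L^2$. The pressure and the $f_i$ produce terms that are $\lesssim\mathcal B$ in $L^2$. This proves \eqref{gr}.

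For $|\alpha|=k$, the computation is justified by Friedrichs' commutator lemma together with a cutoff near $\Gamma$. The cutoff contributes nothing in the limit, since $u$ and $h$ are Lipschitz and their normal components vanish on $\Gamma$.
\end{proof}

Condition \eqref{neg} means that $\Lambda>0$. Increasing $\lambda$ only strengthens \eqref{rates}, so from now on we assume
\begin{equation}\label{half}
\Lambda/2<\lambda<\Lambda .
\end{equation}
For $j\ge1$, let $\mathcal S_j$ be the set of finite sums of functions of the form
\begin{equation}\label{super}
\int_\Theta e^{\mu(\omega)t}g(\omega,x)\dd\omega .
\end{equation}
Here $\Theta$ is a compact subset of a Euclidean space, $\mu:\Theta\to\mathbb C$ is continuous with $\Re\mu\ge j\lambda$, and $g$ is continuous from $\Theta$ to every $H^k$. The class $\mathcal S_j$ is stable under differentiation, conjugation, the projection $P$, and multiplication by smooth functions of $x$. By Fubini's theorem, $\mathcal S_i\cdot\mathcal S_j\subset\mathcal S_{i+j}$. Every element of $\mathcal S_j$ is $O(e^{j\lambda t})$ in every $H^k$ for $t\le0$.

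We now construct a smooth unstable solution of the linearized problem.

\begin{pro}\label{packet}
There is a real solution $\xi\in\mathcal S_1$ of \eqref{lin}, with values in $C^\infty_\sigma$, such that $\|\partial_t\xi(t)\|_0\ge c_0e^{\Lambda t}$ for all $t\le0$ and some $c_0>0$.
\end{pro}

\begin{proof}
Choose a real function $\chi\in C_c^\infty((\lambda^2,\infty))$ with $\chi(\Lambda^2)=1$. Since $\Lambda^2$ is in the spectrum of $F$, we have $\chi(F)\ne0$. By density there is a real $\xi_0\in C^\infty_\sigma$ with $\chi(F)\xi_0\ne0$. Define
\[
\xi(t):=\chi_t(F)\xi_0,\qquad\chi_t(a):=\chi(a)e^{t\sqrt a}.
\]
Then $\xi$ is real and $\partial_t^2\xi=F\xi$. Only the part of the spectrum in $[\lambda^2,\Lambda^2]$ contributes, so for $t\le0$
\[
\|\sqrt{\br}\,\partial_t\xi(t)\|_0\ge\lambda e^{\Lambda t}\|\sqrt{\br}\,\chi(F)\xi_0\|_0 .
\]

Let $\widetilde\chi\in C_c^\infty(\{\Re z>\lambda^2\})$ be an almost analytic extension of $\chi$. This means that $\widetilde\chi=\chi$ on $\mathbb R$ and $\overline\partial\widetilde\chi=O(|\Im z|^N)$ for every $N$. Then $\widetilde\chi(z)e^{t\sqrt z}$ is an almost analytic extension of $\chi_t$. The Helffer--Sj\"ostrand formula \cite[Theorem 8.1]{DS} states that $\phi(F)=-\pi^{-1}\int\overline\partial\widetilde\phi(z)(z-F)^{-1}\dd^2z$ for $\phi\in C_c^\infty(\mathbb R)$, any such extension $\widetilde\phi$, and any self-adjoint $F$. Hence
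\[
\xi(t)=-\frac1\pi\int_{\mathbb C}e^{t\sqrt z}\;\overline\partial\widetilde\chi(z)\,\mathcal R(z)(\br\xi_0)\dd^2z .
\]
By Proposition \ref{smooth}, the amplitude $\overline\partial\widetilde\chi(z)\mathcal R(z)(\br\xi_0)$, extended by zero to the real axis, is continuous with values in every $H^k_\sigma$. Also $\Re\sqrt z\ge\sqrt{\Re z}\ge\lambda$ on the support of $\widetilde\chi$. Thus $\xi\in\mathcal S_1$. Since $\xi$ is smooth, the equation $\partial_t^2\xi=F\xi$ is equivalent to \eqref{lin}.
\end{proof}

Put $U_1=(\varrho_1,u_1,b_1):=(-\xi\cdot\nabla\br,\partial_t\xi,L\xi)$. It solves the linearization of \eqref{pert}. Next we correct $U_1$ to arbitrary order.

\begin{pro}\label{approx}
There are real triples $U_j\in\mathcal S_j$, $j\ge2$, whose last two components take values in $C^\infty_\sigma$, such that for every $N\ge1$ the residual of $\widehat U:=U_1+\dots+U_N$ belongs to $\mathcal S_{N+1}$.
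\end{pro}

\begin{proof}
Consider \eqref{pert} with $(N_1,N_2,N_3)$ replaced by $e^{\mu t}(g_1,g_2,g_3)$, where $\Re\mu>\Lambda$, the $g_i$ are smooth, and $g_3\in C^\infty_\sigma$. Then $\mu^2\notin(-\infty,\Lambda^2]$. By \eqref{force}, a solution is $e^{\mu t}(\varrho,u,b)$ with
\begin{equation}\label{solve}
u=\mathcal R(\mu^2)\big(\mu g_2+Tg_3+g_3\cdot\nabla B-g_1\nabla G\big),\qquad\varrho=\frac{g_1-u\cdot\nabla\br}{\mu},\qquad b=\frac{g_3+Lu}{\mu}.
\end{equation}
By Proposition \ref{smooth}, these functions are smooth and depend continuously on $(\mu,g)$. Moreover, $u,b\in C^\infty_\sigma$.

Let $j\ge2$, and suppose that $U_1,\dots,U_{j-1}$ have been constructed. Substitute $\sum_{i<j}\epsilon^iU_i$ in $(N_1,N_2,N_3)$, and let $N^{(j)}$ be the coefficient of $\epsilon^j$. It is real and belongs to $\mathcal S_j$. Its third component is a sum of commutators of fields in $C^\infty_\sigma$, so it takes values in $C^\infty_\sigma$. After applying $P$, we may assume that the same is true of its amplitudes in \eqref{super}.

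By \eqref{half} we have $j\lambda>\Lambda$. We may therefore apply \eqref{solve} under the integral sign and take the real part. This gives $U_j\in\mathcal S_j$ solving \eqref{pert} with $N^{(j)}$ in place of the nonlinear terms. In the residual of $\widehat U$, all terms of total index at most $N$ cancel. The remaining terms are finitely many products of total index at least $N+1$.
\end{proof}

\begin{proof}[Completion of the proof of Theorem \ref{thm1}]
Let $\delta_1$ and $K$ be given by Lemma \ref{gronwall} with $k+1$ in place of $k$. Choose $N$ such that $\gamma:=(N+1)\lambda>K/2$. Let $\widehat U$ be as in Proposition \ref{approx}. Its residual satisfies $\|R(t)\|_{k+1}\lesssim e^{\gamma t}$ for $t\le0$. Choose $t_0<0$ such that
\[
\|\widehat U(t)\|_{k+2}+\|\partial_t\widehat u(t)\|_{k+1}\le\delta_1\qquad\text{for }t\le t_0 .
\]

For each integer $\nu>-t_0$, Proposition \ref{lwp} gives a solution $U^\nu$ of \eqref{pert} in $H^{k+1}$ with $U^\nu(-\nu)=\widehat U(-\nu)$. Put $V^\nu=U^\nu-\widehat U$. As long as $t\le t_0$ and $\|V^\nu\|_{k+1}\le\delta_1$, the inequality \eqref{gr} yields
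\begin{equation}\label{Vn}
\|V^\nu(t)\|_{k+1}^2\lesssim\int_{-\nu}^te^{K(t-s)}e^{2\gamma s}\dd s,\qquad\text{hence}\qquad\|V^\nu(t)\|_{k+1}\le C_2e^{\gamma t}.
\end{equation}
The constant $C_2$ is independent of $\nu$ and $t_0$. Decrease $t_0$ so that $C_2e^{\gamma t_0}\le\delta_1/2$. By continuity and Proposition \ref{lwp}, the solution $U^\nu$ then exists on $[-\nu,t_0]$ and satisfies \eqref{Vn} there.

The sequence $U^\nu$ is bounded in $H^{k+1}$, and $\partial_tU^\nu$ is bounded in $H^k$ by Lemma \ref{gronwall}. By the theorems of Rellich and Arzel\`a--Ascoli, a subsequence converges in $H^k$, locally uniformly on $(-\infty,t_0]$. Its time derivatives converge weakly. The limit $U$ solves \eqref{pert} and satisfies $\br+\varrho\ge\frac12\min\br$ and $\|U(t)-\widehat U(t)\|_k\le C_2e^{\gamma t}$. Therefore
\[
\|U(t)\|_k\lesssim e^{\lambda t},\qquad\|u(t)\|_0\ge\|u_1(t)\|_0-Ce^{2\lambda t}\ge c_0e^{\Lambda t}-Ce^{2\lambda t}.
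\]
Since $2\lambda>\Lambda$, the last expression is at least $c_0e^{\Lambda t}/2$ for all sufficiently negative $t$. A translation in time gives \eqref{rates}. The final assertion follows with $U^\del{}$ defined by $U^\delta(t):=U(t-t^\delta)$.
\end{proof}

\subsection{Proof of Theorem \ref{thm2}}

Take $t_0<0$ so negative that $\|U(t)\|_3\le\delta_1$ for $t\le t_0$. The constants below do not change when $t_0$ is decreased. Lemma \ref{gronwall} with $\widehat U=0$ gives $\|\partial_tu\|_2\lesssim e^{\lambda t}$. Hence $\nabla U$ and $\partial_tu$ are $O(e^{\lambda t})$ in $L^\infty$, and
\[
\|N_i(t)\|_0\lesssim e^{\lambda t}\|U(t)\|_0,\qquad i=1,2,3 .
\]
Define
\[
\xi(t)=\int_{-\infty}^tu\dd s,\qquad r(t)=\int_{-\infty}^tN_1\dd s,\qquad c(t)=\int_{-\infty}^tN_3\dd s .
\]
Then $\varrho=-\xi\cdot\nabla\br+r$ and $b=L\xi+c$. We introduce the finite quantities
\[
M_0=\sup_{t\le t_0}e^{-\lambda t}\|\sqrt{\br}\,u\|_0,\qquad M_1=\sup_{t\le t_0}e^{-\lambda t}\big(\|U\|_0+\|T\xi\|_0\big).
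\]
For $t\le t_0$ we have
\begin{equation}\label{aux}
\|\sqrt{\br}\,\xi\|_0\le\lambda^{-1}M_0e^{\lambda t},\qquad\|N_i\|_0+\|r\|_0+\|c\|_0\lesssim M_1e^{2\lambda t}.
\end{equation}

By \eqref{force}, the momentum equation becomes
\[
\br\,\partial_tu-T^2\xi+A\xi+\nabla q=Tc+c\cdot\nabla B-r\nabla G+N_2 .
\]
Testing it by $u=\partial_t\xi$ gives the energy identity
\[
\frac12\frac{\mathrm d}{\mathrm dt}\Big(\|\sqrt{\br}\,u\|_0^2+E(\xi)+2\langle c,T\xi\rangle\Big)=\langle N_3,T\xi\rangle+\langle c\cdot\nabla B-r\nabla G+N_2,u\rangle .
\]
Integrating from $-\infty$ and using \eqref{aux}, we get
\begin{equation}\label{en}
\|\sqrt{\br}\,u\|_0^2+E(\xi)\le CM_1^2e^{3\lambda t}\qquad\text{for }t\le t_0 .
\end{equation}
By \eqref{Lam} and density, $E(\xi)\ge-\Lambda^2\|\sqrt{\br}\,\xi\|_0^2$. Thus \eqref{aux} and \eqref{en} imply
\[
(1-\Lambda^2/\lambda^2)M_0^2\lesssim e^{\lambda t_0}M_1^2 .
\]
Since $\lambda>\Lambda$, both $\|u\|_0^2$ and $\|\xi\|_0^2$ are $\lesssim e^{\lambda t_0}M_1^2e^{2\lambda t}$. The same bound holds for $\|T\xi\|_0^2\le E(\xi)+C\|\xi\|_0^2$ by \eqref{en}. It then holds for $\|\varrho\|_0^2$ and $\|b\|_0^2$ by \eqref{aux}.

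Altogether $M_1^2\lesssim e^{\lambda t_0}M_1^2$. Hence $M_1=0$ when $t_0$ is sufficiently negative. The uniqueness in Proposition \ref{lwp} now gives $U\equiv0$.\hfill$\square$

\appendix
\section{Admissible Equilibria}\label{app}

We first verify $(\mathbf{A2})$ for nested pressure surfaces, which proves Corollary \ref{cor1}. As in Arnold's structure theorem \cite{AK}, the starting point is that $B$ and $J$ commute.

\begin{pro}\label{nested}
Suppose that $(\mathbf{A0})$ and $(\mathbf{A1})$ hold, $G=0$, and the equilibrium has nested pressure surfaces. Then $(\mathbf{A2})$ holds with $m=1$.
\end{pro}

\begin{proof}
From $J\times B=\nabla p$ we get $B\cdot\nabla p=J\cdot\nabla p=0$. Taking the curl gives $[B,J]=0$.

Consider an axis on which $p=p_0$, and put $s=|p-p_0|^{1/2}$. Near the axis, both $s$ and $|\nabla p|$ are comparable to the distance from it. For small $s_0$, the component of $\{s<s_0\}$ containing the axis is a tube invariant under $\Phi_\tau$.

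On the axis we have $\nabla^2p\,B=\nabla^2p\,J=0$, so $B$ and $J$ are tangent to it. They have no common zero there, since otherwise $J\times B$ would vanish to second order at that point. As they commute, their ratio $[B:J]\in\mathbb{RP}^1$ is constant along the axis. Thus there are constants $a_1,a_2$ with $a_1^2+a_2^2=1$ such that $a_1B+a_2J$ has no zero on the axis, while $a_1J-a_2B$ vanishes on it. In the tube with its axis removed, put
\[
X_1=a_1B+a_2J,\qquad X_2=\frac{a_1J-a_2B}{s},\qquad X_3=\frac{s\nabla p}{|\nabla p|^2}.
\]
These fields are bounded and $|(X_1\times X_2)\cdot X_3|=1$. So they form a uniformly nondegenerate frame.

Since $Ts=0$, we have $[B,X_1]=[B,X_2]=0$ and $[B,X_3]\cdot\nabla p=0$. The identity $T\partial_ip=-\partial_iB\cdot\nabla p$ gives $|T\nabla p|\lesssim|\nabla p|$. Hence $[B,X_3]$ is a combination of $X_1$ and $X_2$ with bounded coefficients.

Write a vector transported by $\nabla\Phi_\tau$ as $\sum_i\alpha_i(\tau)X_i\circ\Phi_\tau$. Then $\sum_i(\alpha_i'X_i+\alpha_i[B,X_i])=0$ along the orbit. It follows that $\alpha_3$ is constant and $|\alpha_1'|+|\alpha_2'|\lesssim|\alpha_3|$. This gives $|\nabla\Phi_\tau|\lesssim1+|\tau|$ in the tube, including the axis by continuity.

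The complement of the tubes in $\overline\Omega$ is compact and invariant, and $\nabla p\ne0$ on it. There the same argument applies with $s=1$, $a_1=1$ and $a_2=0$.
\end{proof}

We close with two examples in which \eqref{neg} can be checked explicitly.

\emph{RT instability in a general container.} Let $B=0$. Then $(\mathbf{A2})$ is trivial, and \eqref{equil} shows that $\nabla\br\times\nabla G=0$. Suppose that $\nabla\br\cdot\nabla G>0$ in some ball in $\Omega$. For displacements supported in this ball,
\[
E(\xi)=-\int_\Omega\frac{\nabla\br\cdot\nabla G}{|\nabla G|^2}\,(\xi\cdot\nabla G)^2\dd x .
\]
Thus \eqref{neg} holds, and Theorem \ref{thm1} applies.

\emph{Interchange instability of an azimuthal field.} Let $G=0$, and let $\Omega$ be a smooth solid torus of revolution about the $x_3$-axis. In cylindrical coordinates $(r,\theta,x_3)$, take $B=rf(r)e_\theta$ with $f$ smooth, and let $\br$ be any smooth positive function. Then \eqref{equil} holds with $\Pi'(r)=-rf^2$. The map $\Phi_\tau$ is the rotation through the angle $\tau f(r)$, so $(\mathbf{A2})$ holds with $m=1$. For an axisymmetric displacement $\xi=\xi_re_r+\xi_3e_3$ we have $T\xi=f\xi_re_\theta$, and therefore
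\[
E(\xi)=-\int_\Omega r\,(f^2)'\,\xi_r^2\dd x .
\]
Suppose that $(f^2)'>0$ at some point of $\Omega$. A stream function supported near the circle through this point gives \eqref{neg}. The equilibrium is then nonlinearly unstable, whatever the shape of the cross-section.

\end{document}
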